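# Duality of random planar maps *via* colouring: Potts and fuzzy Potts clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We colour the clusters of a critical Fortuin–Kasteleyn (FK) model on a Boltzmann planar map red or blue, independently, and study the red component of the root. This covers the spin clusters of the Potts model and the divide-and-colour model. For arbitrary face weights, we show that colouring reverses the percolation duality of Curien and Richier. If the FK cluster is discrete stable with parameter $\alpha'\in(1,3/2)$, then the spin cluster is discrete stable with parameter $(2\alpha'+3)/(4\alpha'-2)$. For every colouring probability, we determine the exponents of the perimeter and of the size of the red cluster. The size exponent is given by a trigonometric equation, and it matches, through the KPZ formula, the one-arm exponent of CLE percolations. For instance, in the critical three-state Potts model on planar maps, the spin cluster has at least $N$ vertices with probability $N^{-27/17+o(1)}$.

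## 1 Introduction and main results

This work is about the monochromatic clusters of the Potts model, and of its fuzzy version, on random planar maps. Fix nonnegative face weights $\mathsf q=(q_k:k\ge1)$, an edge parameter $p\in(0,1)$ and a cluster weight $Q>0$. A rooted planar map $\mathbf m$ with a set $\omega$ of open edges receives the weight
$$w(\mathbf m,\omega)=p^{\#\text{open}}\,(1-p)^{\#\text{closed}}\,Q^{k(\omega)}\prod_{f\in\mathrm{Faces}(\mathbf m)}q_{\deg f}.$$
Here $k(\omega)$ counts the *FK clusters*, that is, the components of $\omega$, isolated vertices included. We sample $(\mathbf m,\omega)$ proportionally to $w$. We then paint each FK cluster red with probability $r\in(0,1)$ and blue otherwise, independently. This is the *fuzzy Potts model*. When $Q$ is an integer and $r=1/Q$, the red vertices are those carrying a given spin in the $Q$-state Potts model. When $Q=1$, it is the divide-and-colour model of [11].

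Curien and Richier [7] proved that critical Bernoulli percolation turns a Boltzmann map in the dilute regime into one in the dense regime. This is the discrete form of one half of the duality $\kappa\leftrightarrow16/\kappa$ of Miller, Sheffield and Werner [16]. The other half runs backwards: colouring and merging the clusters of a non-simple loop ensemble produces simple loops. On planar maps, the exponents of the merged clusters were known, to our knowledge, only for the Ising model [1]. We determine them for all colourings and all face weights for which the FK cluster is in the dense regime.

Let $\mathbb P$ be the law of the coloured map, conditioned on both ends of the root edge being red. The *red cluster* $\mathcal R$ is the submap induced by the vertices joined to the root by a path of red vertices, along open or closed edges. We write $|\mathcal R|$ for its number of vertices and $L$ for its perimeter, which is the degree of its root face.

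The FK cluster of the root is itself a Boltzmann map. We call the model *critical of index* $\theta\in(1/2,1)$ if this cluster is discrete stable with parameter $\alpha'=\theta+1/2$ (Definition 1). Throughout, we put
$$n=-2\cos\pi\theta\in(0,2),\qquad \rho=rQ.$$

**Theorem 1.** *Assume that the model is critical of index $\theta$. Then $Q\le n^2$, and for every $r\in(0,1)$,*
$$\mathbb P(L\ge\ell)\approx \ell^{-1-2/\theta}.$$
*If $\rho=1$, the spin cluster $\mathcal R$ is a Boltzmann map (conditioned to have an edge). It is discrete stable with parameter*
$$\alpha=\frac12+\frac1\theta=\frac{2\alpha'+3}{4\alpha'-2}.$$

The perimeter exponent does not depend on $r$, but the size exponent does. Let $b\in(0,\theta)$ be the unique solution of
$$n\sin\pi(\theta-b)=\rho\sin\pi b.\tag{1}$$

**Theorem 2.** *Assume that the model is critical of index $\theta$, and let $r\in(0,1)$. The equation*
$$\sin\big(\pi\sigma(1+2\theta-b)\big)=(\rho-1)\sin\big(\pi\sigma(1-b)\big)\tag{2}$$
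*has a unique solution $\sigma\in(0,\frac1{2\theta})$. With $D=1+\frac1\theta-\sigma$, we have*
$$\mathbb E\big[\,|\mathcal R|\ \big|\ L=\ell\,\big]=\ell^{D+o(1)}\qquad\text{and}\qquad \mathbb P(|\mathcal R|\ge N)=N^{-1-2\sigma/D+o(1)}.$$

The first estimate is understood along the possible values of $L$. Criticality is known in two large families, where the results are therefore unconditional.

**Corollary 1.** *Theorems 1 and 2 hold in the following cases.*

1. *The critical self-dual FK planar maps of [21], for every $Q\in(0,4)$, with $\theta=1-\frac1\pi\arccos(\sqrt Q/2)$.*
2. *Critical bond percolation ($Q=1$) on a bipartite discrete stable map with parameter $\alpha_0\in(3/2,2]$, with $\theta=1/(\alpha_0-1/2)$.*

In the first family we obtain, for example, the following values.

| Cluster | $\theta$ | $\sigma$ | $D$ | tail of $L$ | tail of the size |
|---|---|---|---|---|---|
| Ising, one spin | $3/4$ | $1/2$ | $11/6$ | $11/3$ | $17/11$ |
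| 3-state Potts, one spin | $5/6$ | $1/2$ | $17/10$ | $17/5$ | $27/17$ |
| 3-state Potts, two spins | $5/6$ | $1/3$ | $28/15$ | $17/5$ | $19/14$ |

**Remark.** A simple loop of length $\ell$ is expected to enclose an area $\ell^2$, so the quantum exponent of the red cluster is $1-D/2$. The KPZ formula sends it to the Euclidean exponent
$$\frac{\theta\sigma^2}{2}-\frac{(1-\theta)^2}{2\theta}.$$
For the three rows above this gives $5/96$, $7/80$ and $4/135$. More generally, take $Q=n^2$, $\kappa=4\theta$ and the SLE weight $2(\theta-b-1)$. Then (1) becomes the relation of [17] between that weight and the colouring probability. Equation (2) becomes the equation of Liu, Sun, Yu and Zhuang [14, Theorem 1.1] for the one-arm exponent of CLE percolations. They ask whether their exponent can be reached without the integrability of Liouville conformal field theory. Here its equation comes out of three random walks. We make no claim about the continuum, and we do not treat the boundary case $\theta=1$, which includes $Q=4$.

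**Context.** Albenque and Ménard [1] found the exponents of Ising clusters in random triangulations from an algebraic solution of that model. Janke and Weigel [13] compared the KPZ predictions for Potts spin clusters with simulations. FK clusters have been studied through the gasket decomposition [5] and through Sheffield's bijection [21, 10], and Berestycki and Da Silva [3] obtained their exact partition function. A recent preprint [18] announces the conformal scaling limit of self-dual FK maps. We do not use it, and a scaling limit does not by itself count the vertices in a cluster of vanishing density.

Our starting point is the method of [7], which builds on the islands of [4]. One observes that a cluster is again a Boltzmann map. One then finds its partition function by peeling along a boundary until a cut-edge closes the exploration, and by applying the cyclic lemma. We run this argument on the red cluster, whose face weights are unknown. It shows that two Laurent series are inverse to each other. Inverse relations of this type are familiar in the matrix-model treatment of the Potts model [15, 22, 2].

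The two series generate random walks of stable indices $\theta$ and $1/\theta$. Only the first is given. We recover the second from its trace on a half-line, using Zolotarev's duality [23] and an analyticity argument in the spirit of Rossberg's restricted convergence [19]. Finally, marking a vertex leads to a positive linear system, which we solve by comparison with power functions.

Section 2 contains the cluster decompositions and Section 3 the peeling identities. Theorem 1 is proved in Section 4 and Theorem 2 in Section 5.

**Notation.** We write $x_\ell\approx y_\ell$ if $x_\ell/y_\ell$ is slowly varying. The letters $c$ and $C$ without indices denote positive constants that may change from line to line. We put $\beta=1-p$, and $[m^j]$ extracts a coefficient.

## 2 Boltzmann maps and their clusters

### 2.1 Discs, islands and criticality

Maps are rooted at a corner and need not be bipartite. A *disc* is a map whose root face receives no weight; its boundary need not be simple. The one-vertex map has perimeter $0$. The model is *admissible* if the maps with a marked vertex have finite total weight, and if the same holds for the marked discs of each fixed perimeter.

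Let $C_\ell$ be the weight of the discs of perimeter $\ell$ whose boundary edges are all open, with no factor $Q$ for the root cluster. An *island* of perimeter $k$ is a disc bounded by a simple cycle of length $k$, in which every inner edge incident to the boundary is closed. Let $I_k$ be the weight of these islands, counting inner edges, inner faces and clusters of inner vertices. Cutting along the root cluster gives, as in [4, 7],
$$C_\ell=\sum_{\mathbf c}p^{\#\mathrm{Edges}(\mathbf c)}\prod_{f\text{ inner face of }\mathbf c}I_{\deg f},\tag{3}$$
where $\mathbf c$ ranges over the maps of perimeter $\ell$.

Put $d=2$ if $q_k=0$ for all odd $k$, and $d=1$ otherwise. All perimeters are multiples of $d$, and our sequences are indexed by such multiples. Every $C_\ell$ is then positive. To see this, add pendant edges to a single vertex or, if $d=1$, to a loop enclosing one odd face.

**Definition 1.** An admissible model is *critical of index* $\theta\in(1/2,1)$ if there are $x_*>0$ and a slowly varying function $\mathcal L$ such that
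$$\sum_{j\ge\ell}C_j\,x_*^{-j-1}\sim\mathcal L(\ell)\,\ell^{-\theta},\qquad \sum_{k\ge\ell}I_k\,x_*^{k-1}\sim n\,\mathcal L(\ell)\,\ell^{-\theta}.$$

More generally, we call a Boltzmann map *discrete stable with parameter $\alpha$* when the analogous tails of its disc function and of its face weights are both $\approx\ell^{1/2-\alpha}$. For bipartite maps this agrees with [7, Proposition 4].

*Proof of Corollary 1.* We check Definition 1 in each case.

In the first case, $n=\sqrt Q$, $p=n/(1+n)$ and $q_k=n\,t^{k/2}$ with $t=\frac{n+1}{8n(n+2)}$. By [10], the maps with $N$ edges have total weight $N^{-1-1/\theta+o(1)}$. Since $\theta<1$ and all $q_k$ are positive, the model is admissible. Let $W_\ell$ be the disc function of the fully packed $O(n)$ model on triangulations, with weight $y=(8(n+2))^{-1/2}$ per triangle. The loop representation [5] gives
$$C_\ell=p^{\ell/2}W_\ell,\qquad I_k=p^{-k/2}\,n\sum_{j\ge0}\binom{j+k-1}{j}y^{j+k}W_j.$$
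By [3], $W_\ell\sim c\,(2y)^{-\ell}\ell^{-1-\theta}$. The probability distribution $j\mapsto\binom{j+k-1}{j}2^{-j-k}$ concentrates around $k$, with exponential bounds. Hence $I_kx_*^{k-1}\sim n\,C_kx_*^{-k-1}$ for $x_*=\sqrt p/(2y)$.

In the second case, the cluster is discrete stable with parameter $\theta+1/2$ by [7, Theorem 1]. Both tails are regularly varying by [7, Proposition 4]. Karamata's theorem, applied to the integral formula in the proof of that proposition, gives the classical value $-2\sin\pi(\theta+\frac12)=n$ for their ratio. ∎

### 2.2 Red clusters are FK-decorated Boltzmann maps

In a coloured map, a red cluster of $\omega$ has weight $\rho$ and a blue one has weight $Q-\rho$. A *hole* is a coloured island in which every inner edge incident to the boundary leads to a blue inner vertex. Let $v_k\le I_k$ be the weight of the holes of perimeter $k$.

The *red model* is the FK model with face weights $(v_k)$, edge parameter $p$ and cluster weight $\rho$. Let $S_\ell$ be its weight for the discs of perimeter $\ell$, with no factor $\rho$ for the root cluster.

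**Proposition 1.** *Under $\mathbb P$, the map $\mathcal R$ with its open edges follows the red model, conditioned to have an edge. In particular $\mathbb P(L=\ell)\propto v_\ell S_\ell$, and $\mathcal R$ is a Boltzmann map with weights $(v_k)$ when $\rho=1$. Moreover, the red model has the same $C_\ell$ and $I_k$ as the original model.*

*Proof.* Cutting a coloured map along $\mathcal R$ leaves one hole in each face of $\mathcal R$. This is a bijection which preserves weights, and it proves the first claim. When $\rho=1$, summing over $\omega$ gives $p+\beta=1$ for each edge.

Now take an island, or a disc with open boundary, in the original model. Declare its boundary red, and expand $Q=\rho+(Q-\rho)$ for every other cluster. Cutting along the red component of the boundary produces an object of the same kind in the red model, with a hole in each inner face. This is again a weight-preserving bijection. ∎

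### 2.3 Pointed discs and cylinders

We use two classical formulas; see [6, Chapter 2] and [8, Chapter 3]. Give an extra weight $\lambda$ to each vertex in (3), and regard $\lambda$ and the $I_k$ as independent variables. There is a Laurent polynomial $P(z)=u_0+u_1(z+z^{-1})$ such that
$$\frac{\partial C_j}{\partial\lambda}=[z^0]P^j,\qquad \frac{\partial C_j}{\partial I_k}=\frac1k\sum_{h\ge1}h\,[z^h]P^j\,[z^h]P^k.\tag{4}$$
Here $u_0$ and $u_1^2$ are power series in the weights with nonnegative coefficients, and $u_1>0$.

Admissibility makes $u_0$ and $u_1$ finite at $\lambda=1$. Integrating the first formula over $\lambda\in[0,1]$ shows that $C_j$ has exponential growth rate $P(1)$. Thus $P(1)=x_*$ in a critical model. We let $Z$ be the symmetric random walk whose steps have generating function $P(z)/x_*$.

## 3 Peeling explorations and cut-edges

In this section we work in the red model, with an extra weight $\lambda$ per vertex (per inner vertex for islands). All weights are indeterminates. Series are graded by the number of edges, and in each degree they have finitely many negative powers of $m$ or $x$. Put
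$$S(m)=\sum_{\ell\ge0}S_\ell m^{-\ell-1},\quad V(m)=\sum_{k\ge1}v_km^{k-1},\quad C(x)=\sum_{\ell\ge0}C_\ell x^{-\ell-1},\quad I(x)=\sum_{k\ge1}I_kx^{k-1},$$
and
$$A(m)=m-\beta V(m)-\beta\rho S(m),\qquad B(x)=x+\beta I(x)+\beta\rho C(x).$$

**Proposition 2.** *The series $A$ and $B$ are inverse to each other under composition.*

The proof rests on two explorations, one for discs and one for islands.

### 3.1 Exploring a disc

**Lemma 1.** *For $i\ge0$, we have $\beta\rho\,C_i=-\frac1{i+1}[m^{-1}]A(m)^{i+1}$.*

*Proof.* Follow the root face of a disc from the root corner. Let $H_{i,f}$ be the weight of the discs of perimeter $i+f$ in which the first $i$ edge sides belong to open edges. We call the other $f$ sides free. Thus $H_{0,f}=S_f$ and $H_{i,0}=C_i$.

For $f\ge1$, reveal the edge carrying the first free side. There are three cases.

- It is open, and the open segment grows by one.
- It is closed and borders an inner face of degree $k$. Deleting it merges that face with the root face.
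- It is a closed cut-edge. Its other side is then free too, and deleting it detaches a disc of some perimeter $j$ with its own clusters.

Each operation is reversible, so
$$H_{i,f}=H_{i+1,f-1}+\beta\sum_kv_kH_{i,f+k-2}+\beta\rho\sum_{j\le f-2}S_jH_{i,f-j-2}.$$
Let $H_i$ be the linear form $m^f\mapsto H_{i,f}$, and let $\mathcal Tu$ be the part of $A(m)u(m)$ with nonnegative powers. The recursion reads $H_{i+1}=H_i\circ\mathcal T$. Since $\beta\rho H_0(u)=-[m^{-1}]A(m)u(m)$, we get
$$-\beta\rho\,C_i=[m^{-1}]\,A\cdot\mathcal T^i1.$$
The right side sums over walks with $i+1$ steps, weighted by the coefficients of $A$, that stay nonnegative and then end at $-1$. An integer sequence with sum $-1$ has exactly one cyclic shift with this property. The lemma follows. ∎

### 3.2 Exploring an island

**Lemma 2.** *We have $x+\beta I(x)=-[m^{-1}]\log\dfrac{A(m)-x}{m}$, where the logarithm is expanded in powers of $x$ and $\beta$.*

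*Proof.* Contract the boundary of an island to a vertex $o$. Record each boundary edge by a dangling leg at $o$, which contributes $1$ to the degree of its face. All edges at $o$ are closed.

Let $J_{i,f}$ be the weight of such maps with $i$ legs, rooted at a corner of $o$, with an unweighted root face of degree $f$. Then $J_{i,0}=\mathbf 1_{i=0}$. Deleting the root leg of an island gives $I_k=\sum_jv_jJ_{k-1,j-1}$.

For $f\ge1$, the root corner is followed by a leg, a closed edge bordering an inner face, or a closed cut-edge. With $J_{-1,\cdot}=0$, this gives
$$J_{i,f}=J_{i-1,f-1}+\beta\sum_kv_kJ_{i,f+k-2}+\beta\rho\sum_{j\le f-2}S_jJ_{i,f-j-2}.$$
Put $J=\sum_{i,f}J_{i,f}x^im^{-f}$. The recursion says that $J\cdot(A-x)$ contains only positive powers of $m$. Hence $\log J+\log\frac{A-x}m$ contains no negative power, and
$$[m^{-1}]J=[m^{-1}]\log J=-[m^{-1}]\log\frac{A-x}{m}.$$
The case $f=1$ of the recursion gives $[m^{-1}]J=x+\beta[m^0](JV)=x+\beta I(x)$. ∎

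### 3.3 The inverse relation

*Proof of Proposition 2.* In degree zero, $A(m)=m$. So $A$ has a compositional inverse $\tilde B$, and the substitution $x=A(m)$ preserves residues. Integration by parts gives, for $j\in\mathbb Z$,
$$[x^j]\tilde B=\operatorname{Res}\,m\,A^{-j-1}\mathrm dA=\begin{cases}\frac1j[m^{-1}]A^{-j}&\text{if }j\ne0,\\[2pt] -[m^{-1}]\log(A/m)&\text{if }j=0.\end{cases}$$
This equals $[x^j]B$, by Lemma 1 for $j<0$ and by Lemma 2 for $j\ge0$. ∎

Let $\partial$ denote the derivative in $\lambda$ with the $v_k$ fixed.

**Corollary 2.** *For $\ell\ge0$ and $j,k\ge1$,*
$$\beta\rho\,S_\ell=\frac1{\ell+1}[x^{-1}]B^{\ell+1},\qquad [m^{-j}]A^{-k}=\frac kj[x^k]B^j,\tag{5}$$
$$\partial S_\ell=[x^{-1}]\,B^\ell\big(\partial C+\rho^{-1}\partial I\big),\qquad \partial I_k=\rho\,[m^{-1}]\,A^{-k}\,\partial S.\tag{6}$$

*Proof.* For (5), integrate $-\operatorname{Res}A\,m^\ell\mathrm dm$ and $\operatorname{Res}A^{-k}m^{j-1}\mathrm dm$ by parts, and substitute $m=B(x)$. For (6), differentiate the first identity of (5) and the identity of Lemma 2. ∎

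Both $B$ and
$$A^{-1}=\frac1m\sum_{i\ge0}\Big(\frac{\beta V+\beta\rho S}{m}\Big)^i\tag{7}$$
have nonnegative coefficients; here and below $A^{-1}$ means $1/A$. Therefore (5) and (6) remain true in $[0,\infty]$ when the weights take their numerical values.

## 4 Duality of the two walks

From now on the model is critical of index $\theta$, and $\lambda=1$ unless stated otherwise.

### 4.1 Stable laws

We recall some facts from [9, Chapter XVII] and [23, Chapter 2]. Let $g_{\chi,\nu}$ be the inverse Fourier transform of
$$u\mapsto\exp\big(-|u|^\chi e^{-i\pi\chi(\nu-1/2)\operatorname{sgn}u}\big),\qquad \chi|\nu-\tfrac12|<\tfrac12.$$
For $\chi<1$ and $\nu\in(0,1)$, it is a positive probability density. For $\chi\in(1,2)$, it is nonnegative if and only if $1-1/\chi\le\nu\le1/\chi$, and it is then a probability density. The right and left tails of the corresponding stable law have constants proportional to $\sin\pi\chi\nu$ and $\sin\pi\chi(1-\nu)$. Moreover,
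$$\int_0^\infty y^{-s}g_{\chi,\nu}(y)\,\mathrm dy=\frac{\sin\pi\nu s}{\sin\pi s}\,\frac{\Gamma(1+s/\chi)}{\Gamma(1+s)}\qquad(-\chi<s<1).\tag{8}$$

When $\frac{1-\theta}2<b<\theta$, the function $g_{1/\theta,1-b}$ is entire. The standard series expansions give Zolotarev's duality: for $y<0$,
$$|y|^{-1-1/\theta}g_{\theta,b/\theta}\big(|y|^{-1/\theta}\big)=\frac1\pi\sum_{j\ge1}\frac{\Gamma(1+j\theta)}{j!}\sin(\pi jb)\,y^{j-1}=g_{1/\theta,1-b}(y).\tag{9}$$

### 4.2 The direct walk

Put $m_*=B(x_*)<\infty$. Let $X$ be the random walk whose steps have generating function $B(x_*z)/m_*$. These steps have span $d$, and they are odd when $d=2$.

By Proposition 1 and Definition 1, their right and left tails are regularly varying with index $-\theta$, in the ratio $n:\rho$. In view of (1), there is a function $a_\ell\approx\ell^{1/\theta}$ such that $X_\ell/a_\ell$ converges in law to the density $g_{\theta,b/\theta}$. Gnedenko's local limit theorem [12, Theorem 4.2.1] gives
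$$P(X_\ell=j)=\frac d{a_\ell}\Big(g_{\theta,b/\theta}(j/a_\ell)+o(1)\Big),\quad\text{uniformly in }j\equiv\ell\pmod d.\tag{10}$$
The first identity of (5) therefore yields
$$m_*^{-\ell}S_\ell=\frac{x_*m_*}{\beta\rho\,(\ell+1)}P(X_{\ell+1}=-1)\sim\frac c{\ell\,a_\ell}.\tag{11}$$
We let $\tilde a_k\approx k^\theta$ be an asymptotic inverse of $a$.

### 4.3 The inverse walk

Define a measure on $\mathbb Z$ by $\mu(j)=x_*m_*^j[m^j]A^{-1}$. It involves the unknown weights $v_k$. However, (5) gives its convolution powers on the negative half-line:
$$\mu^{*k}(-j)=\frac kj\,P(X_j=k)\qquad(j,k\ge1).\tag{12}$$

**Proposition 3.** *We have $Q\le n^2$ and $b>1-\theta$. The measure $\mu$ is a probability measure. If $Y$ is the random walk with step law $\mu$, then $Y_k/\tilde a_k$ converges in law to the density $g_{1/\theta,1-b}$, and $\sup_jP(Y_k=j)\le C/\tilde a_k$.*

*Proof.* **Total mass.** By (10) and (12), $\mu(-j)\sim c/(ja_j)$ along $j\equiv1\pmod d$. Moreover, for large $k$,
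$$c\le\mu^{*k}(\mathbb Z_{<0})\le Ck.$$
The lower bound comes from $j\in[\tilde a_k,2\tilde a_k]$, and the upper bound from $\sum_j1/(ja_j)<\infty$.

The lower bound excludes $\mu(\mathbb Z)<1$. Suppose that $\mu(\mathbb Z)>1$. Then some finite measure $\mu'\le\mu$, supported in an interval $[-M,M]$, has mass larger than $1$. Hence
$$\mu^{*k}(\mathbb Z_{<0})\ge\mu'(\mathbb Z)^{k-1}\mu\big((-\infty,-Mk]\big)$$
grows exponentially, which contradicts the upper bound. So $\mu(\mathbb Z)=1$.

**Analytic continuation.** Let $\phi$ be the characteristic function of $\mu$. Since $\mu(-1)>0$, we have, for $0<|u|\le\pi/d$,
$$1-|\phi(u)|^2\ge2\mu(-1)\sum_{j\ge2}\mu(-j)\big(1-\cos((j-1)u)\big)\ge\frac c{a_{1/|u|}}.$$
Fix $\eta\in(1,1/\theta)$ and write $N=\tilde a_k$. Potter's bounds give $|\phi(u/N)|^k\le Ce^{-c|u|^\eta}$ for $|u|\le\pi N/d$. The entire functions
$$p_k(y)=\frac1{2\pi}\int_{-\pi N/d}^{\pi N/d}e^{-iuy}\phi(u/N)^k\,\mathrm du$$
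are therefore uniformly bounded on $\mathbb R$ and on every compact subset of $\mathbb C$. They satisfy
$$p_k(j/N)=\tfrac Nd\,\mu^{*k}(j)\qquad\text{for }j\equiv k\pmod d.$$
This already gives the bound on $\sup_jP(Y_k=j)$.

By (10), (12) and equicontinuity, $p_k(y)$ converges to the left side of (9) for each $y<0$. Assume that $b>(1-\theta)/2$. By Vitali's theorem, $p_k\to g_{1/\theta,1-b}$ locally uniformly on $\mathbb C$. The limit is nonnegative on $\mathbb R$, which forces $b\ge1-\theta$. It is then a probability density, and convergence in law follows.

**The range of $b$.** The argument applies to every $\rho\in(0,Q)$. By (1), $b$ is a continuous and strictly decreasing function of $\rho$. It tends to $\theta$ as $\rho\to0$, and it equals $1-\theta$ at $\rho=n^2$. We have just excluded the interval $(\frac{1-\theta}2,1-\theta)$. Therefore $Q\le n^2$, and $b>1-\theta$ for all $\rho<Q$. ∎

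### 4.4 Proof of Theorem 1

Let $\mu_0$ be the measure with generating function $\beta(V+\rho S)(m_*z)/(m_*z)$. By (7) and Proposition 3, it is finite and
$$\sum_j\mu_0(j)e^{iuj}=1-\frac{x_*}{m_*}\,\frac{e^{-iu}}{\phi(u)}.$$
With $N=\tilde a_k$, we have $k(1-\phi(u/N))\to\psi(u)$, the characteristic exponent of $g_{1/\theta,1-b}$. Also $k/N^2\to0$, because $\theta>1/2$. Hence
$$k\Big(\sum_j\mu_0(j)\big(e^{iuj/N}-1\big)-\frac{x_*}{m_*}\frac{iu}N\Big)\longrightarrow-\frac{x_*}{m_*}\psi(u).$$
This is a convergence of infinitely divisible laws, so the Lévy measures converge. The limiting right tail is nonzero, since $\sin(\pi(1-b)/\theta)>0$. Thus $k\,\mu_0([N,\infty))\to c$, which means that
$$\sum_{j\ge\ell}v_jm_*^j\sim\frac c{a_\ell}\approx\ell^{-1/\theta}.\tag{13}$$

Proposition 1, (11), (13) and a summation by parts give $\mathbb P(L\ge\ell)\sim c/(\ell a_\ell^2)$. When $\rho=1$, the cluster $\mathcal R$ is a Boltzmann map with face weights $v_k$ and disc function $S_\ell$. Then (11) and (13) say that it is discrete stable with parameter $1/2+1/\theta$. ∎

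## 5 Size of the red cluster

### 5.1 A positive linear system

Normalise the pointed partition functions by
$$G_\ell=m_*^{-\ell}\,\partial S_\ell,\qquad F_j=x_*^{-j}\,\partial C_j,\qquad K_k=\rho^{-1}x_*^k\,\partial I_k.$$
Each $G_\ell$ is positive, and it is finite by admissibility.

On $\{Z_j>0\}$, let $\tau_j$ be the time at which an independent copy of $Z$ first reaches the level $Z_j$. Define the operators
$$\mathsf X_+h(\ell)=E[h(X_\ell);X_\ell\ge0],\qquad \mathsf X_-h(\ell)=E[h(-X_\ell);X_\ell<0],$$
$$\mathsf Yh(k)=E[h(Y_k);Y_k\ge0],\qquad \mathsf Zh(j)=E[h(\tau_j);Z_j>0].$$
They respect parity when $d=2$. Put $z_j=P(Z_j=0)\le C(1+j)^{-1/2}$.

The walk $Z$ first reaches a level $h\ge1$ at time $k$ with probability $\frac hkP(Z_k=h)$. So (6), together with (4) and the chain rule, becomes
$$G=\mathsf X_+F+\mathsf X_-K,\qquad K=\mathsf YG,\qquad F=z+\rho\,\mathsf ZK.\tag{14}$$
In other words, $G=G^\circ+\mathsf TG$, where
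$$G^\circ=\mathsf X_+z>0,\qquad \mathsf T=(\mathsf X_-+\rho\,\mathsf X_+\mathsf Z)\,\mathsf Y.$$
As formal series, the entries of $\mathsf Y$ are divisible by $\beta$. Iterating in each degree, and then evaluating the nonnegative series, we obtain
$$G=\sum_{j\ge0}\mathsf T^jG^\circ.\tag{15}$$

**Lemma 3.** *Let $h\ge0$ be regularly varying with index $-s$, and let $\mathcal X$ and $\mathcal Y$ be the limits in law of $X_\ell/a_\ell$ and $Y_k/\tilde a_k$. Then the following functions are finite, and*
$$\mathsf X_\pm h(\ell)\sim h(a_\ell)\,E[|\mathcal X|^{-s};\pm\mathcal X>0]\qquad(-\theta<s<1),$$
$$\mathsf Yh(k)\sim h(\tilde a_k)\,E[\mathcal Y^{-s};\mathcal Y>0]\qquad(|s|<1),$$
$$\mathsf Zh(j)\sim\frac{h(j)}{2\cos\pi s}\qquad(|s|<\tfrac12).$$

*Proof.* By Potter's bounds, it suffices to combine convergence in law with uniform integrability of the relevant powers.

For $X$ and $Y$, negative powers are controlled by the bounds $C/a_\ell$ and $C/\tilde a_k$ on point probabilities. Positive powers are controlled because the moments of order smaller than the stable index stay bounded [12, Lemma 5.2.2].

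The event $\{Z_j>0\}$ has probability tending to $1/2$. On it, $\tau_j/j$ converges in law to $\mathcal C^2$, where $\mathcal C$ is a standard Cauchy variable, and $E|\mathcal C|^{-2s}=1/\cos\pi s$. Uniform integrability follows from
$$P(\tau_j\le i,\ Z_j>0)\le C\sqrt{i/j},\qquad P(\tau_j>i,\ Z_j>0)\le C\sqrt{j/i}.$$
The first bound uses $\sup_hP(Z_j=h)\le C/\sqrt j$ and $E\max_{l\le i}Z_l\le C\sqrt i$. The second uses $E|Z_j|\le\sqrt j$ and the fact that level $h$ is not reached by time $i$ with probability at most $Ch/\sqrt i$. ∎

Put $h_s(\ell)=(1+\ell)^{-s}$. Lemma 3 and (8) show that, for $|s|<\frac1{2\theta}$,
$$\mathsf Th_s\sim\Lambda(s)\,h_s,\qquad \Lambda(s)=\frac{\sin\pi(1-b)s}{\sin\pi s\,\sin\pi\theta s}\Big(\sin\pi(\theta-b)s+\frac{\rho\sin\pi bs}{2\cos\pi\theta s}\Big).\tag{16}$$
The Gamma factors of $\mathcal X$ and $\mathcal Y$ have cancelled.

The function $\Lambda$ is even. It is strictly convex, being the Mellin transform of a positive measure with a density, and it tends to $+\infty$ at $\pm\frac1{2\theta}$. Since $\rho<4$ and $b>1-\theta$,
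$$\Lambda(0)=(1-b)\Big(1+\big(\tfrac\rho2-1\big)\tfrac b\theta\Big)<(1-b)\Big(1+\tfrac b\theta\Big)<1.$$
So $\Lambda=1$ at exactly one point $\sigma\in(0,\frac1{2\theta})$. The product-to-sum formulas give
$$\Lambda(s)-1=\frac{\sin\pi bs}{\sin\pi s\,\sin2\pi\theta s}\Big((\rho-1)\sin\pi(1-b)s-\sin\pi(1+2\theta-b)s\Big).$$
Thus $\sigma$ is the unique solution of (2) in this interval. For later use, note that
$$\sigma<1,\qquad 2\theta\sigma<1,\qquad 2\sigma<D.$$

### 5.2 The mean size

**Lemma 4.** *For $|s|<\sigma$, we have $G\le Ch_s$ and $\sum_j\mathsf T^jh_s\le Ch_s$. Moreover, $G_\ell=\ell^{-\sigma+o(1)}$.*

*Proof.* Choose $\Lambda(s)<\delta<1$, and $\ell_0$ such that $\mathsf Th_s\le\delta h_s$ beyond $\ell_0$. Lemma 3 gives $G^\circ_\ell\le\ell^{-1/(2\theta)+o(1)}$. So we can choose $C$ such that $G\le Ch_s$ on $[0,\ell_0]$ and $G^\circ\le C(1-\delta)h_s$ everywhere. By induction, every partial sum of (15) is at most $Ch_s$. This proves the first bound.

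Next, $G-\mathsf TG=G^\circ$ is positive. For $C$ large, the function $H=h_s+CG$ therefore satisfies $H-\mathsf TH\ge c\,h_s$ everywhere. Telescoping gives $c\sum_j\mathsf T^jh_s\le H$, which is the second bound. Taking $s=0$, we obtain a maximum principle:
$$\text{if }u\ge0\text{ is bounded, then }\mathsf T^ju\to0;\quad\text{if in addition }u\le\mathsf Tu,\text{ then }u=0.\tag{17}$$

Finally, let $s\in(\sigma,\frac1{2\theta})$. Then $\mathsf Th_s\ge h_s$ beyond some $\ell_0$. Choose $c$ such that $G\ge c\,h_s$ on $[0,\ell_0]$. The bounded function $u=(c\,h_s-G)_+$ satisfies $u\le\mathsf Tu$, so it vanishes. Hence $G\ge c\,h_s$ everywhere. ∎

By Proposition 1, $\mathbb E[\,|\mathcal R|\mid L=\ell\,]=\partial S_\ell/S_\ell$. Lemma 4 and (11) now give the first estimate of Theorem 2.

### 5.3 The tail of the size

Take $\lambda=1-\varepsilon$ and put $\ell_\varepsilon=\varepsilon^{-1/D}$. A superscript $\lambda$ refers to the red model with vertex weight $\lambda$, still normalised by $x_*$ and $m_*$. The system (14) holds for it, with operators whose entries are smaller.

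The difference $U=G-G^\lambda$ is nonnegative and bounded. Subtracting the two systems gives
$$U=\mathsf TU+e,\qquad 0\le e\le e_X+\mathsf X_+e_Z+(\mathsf X_-+\rho\,\mathsf X_+\mathsf Z)\,e_Y,\tag{18}$$
where
$$e_X=(\mathsf X_+-\mathsf X_+^\lambda)F+(\mathsf X_--\mathsf X_-^\lambda)K,\qquad e_Y=(\mathsf Y-\mathsf Y^\lambda)G,\qquad e_Z=z-z^\lambda+\rho(\mathsf Z-\mathsf Z^\lambda)K.$$

We write $\preccurlyeq$ for an inequality that holds up to a constant times an arbitrarily small power of $1/\varepsilon$ and of the indices involved. An index equal to $0$ is read as $1$. By Lemmas 3 and 4,
$$G_\ell\preccurlyeq\ell^{-\sigma},\qquad F_j,\ K_j\preccurlyeq j^{-\theta\sigma}.$$

**Lemma 5.** *We have*
$$e_X(\ell)\preccurlyeq\ell^{-\sigma}\min(1,\ell/\ell_\varepsilon)^{2\sigma},\qquad e_Y(k),\ e_Z(k)\preccurlyeq k^{-\theta\sigma}\min(1,k^\theta/\ell_\varepsilon)^{2\sigma}.$$

*Proof.* The bounds with $1$ in place of the minimum follow from $e_X\le G$, $e_Y\le K$ and $e_Z\le F$. For the others, recall that a power series in $\lambda$ with nonnegative coefficients loses at most $\varepsilon$ times its derivative at $1$ when $\lambda$ decreases to $1-\varepsilon$.

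**The walk $Y$.** We have $\partial A^{-k}=k\beta\rho\,\partial S\,A^{-k-1}$. Also $\sum_{i+j=y-1}G_iG_j\preccurlyeq y^{1-2\sigma}$, because $\sigma<1$. By Lemma 3,
$$e_Y(k)\preccurlyeq\varepsilon k\,E\big[Y_{k+1}^{1-2\sigma};Y_{k+1}>0\big]\preccurlyeq\varepsilon\,k^{1+\theta-2\theta\sigma}=k^{-\theta\sigma}(k^\theta/\ell_\varepsilon)^D.$$
This suffices, since $D>2\sigma$.

**The walk $X$.** Let $\Delta(j)\ge0$ be the mass that the step law loses at $j$. The derivative bound gives $\Delta(j)\preccurlyeq\varepsilon|j|^{-\theta\sigma}$. Using also the tails of the step law,
$$\sum_{i\le|j|<2i}\Delta(j)\preccurlyeq\min\big(\varepsilon\,i^{1-\theta\sigma},\,i^{-\theta}\big).$$
Put $h(x)=(1+|x|)^{-\theta\sigma}$. We claim that $E\,h(X_{\ell-1}+j)\preccurlyeq|j|^{-\theta\sigma}$.

By (10), $\sup_xE\,h(X_{\ell-1}+x)\preccurlyeq\ell^{-\sigma}$, which settles the case $|j|\le\ell^{1/\theta}$. For larger $|j|$, only the event $|X_{\ell-1}|>|j|/2$ needs attention. On it, one of the two halves of the walk has a displacement larger than $|j|/4$. This has probability $\preccurlyeq\ell|j|^{-\theta}$, by Markov's inequality with a moment of order close to $\theta$. Averaging over the other half contributes a factor $\preccurlyeq\ell^{-\sigma}$. Since $\ell^{1-\sigma}|j|^{-\theta}\le|j|^{-\theta\sigma}$, the claim follows.

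Replacing the $\ell$ steps one at a time, and summing over dyadic $i$, we get
$$e_X(\ell)\preccurlyeq\ell\sum_i\min\big(\varepsilon\,i^{1-2\theta\sigma},\,i^{-\theta-\theta\sigma}\big)\preccurlyeq\ell\,\ell_\varepsilon^{-1-\sigma}=\ell^{-\sigma}(\ell/\ell_\varepsilon)^{1+\sigma}.$$
Indeed, the largest terms have $i$ of order $\ell_\varepsilon^{1/\theta}$. This suffices, since $1+\sigma>2\sigma$.

**The walk $Z$.** Let $P^\lambda$ be the polynomial of (4) for the weights $\lambda$ and $I_k^\lambda$, and put $x_\lambda=P^\lambda(1)$. Each coefficient of $P$ decreases by at most $x_*-x_\lambda$. So $P^\lambda\ge(1-\delta)P$ coefficientwise, with $\delta=C(1-x_\lambda/x_*)$. By (4),
$$(x_\lambda/x_*)^j\ge x_*^{-j}C_j^\lambda\ge x_*^{-j}C_j-\varepsilon F_j.$$
Fix a small $\eta>0$, and sum this over $i\le j<2i$ with $i=\lfloor\ell_\varepsilon^{1/\theta-\eta}\rfloor$. The first term on the right contributes $\approx i^{-\theta}$. The second contributes $\preccurlyeq i^{-\theta}(i^\theta/\ell_\varepsilon)^D$, which is negligible. Thus $(x_\lambda/x_*)^i\ge i^{-2}$ for small $\varepsilon$, and so $\delta\preccurlyeq\ell_\varepsilon^{-1/\theta}$.

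The entry $(j,k)$ of $\mathsf Z$ loses at most a proportion
$$1-(1-\delta)^{j+k}\le\big(\delta(j+k)\big)^{2\theta\sigma},$$
and $z_j$ loses at most a proportion $(\delta j)^{2\theta\sigma}$. Since $\theta\sigma<1/2$, Lemma 3 gives
$$e_Z(j)\preccurlyeq\delta^{2\theta\sigma}j^{\theta\sigma}\preccurlyeq j^{-\theta\sigma}(j^\theta/\ell_\varepsilon)^{2\sigma}.\qquad∎$$

*End of the proof of Theorem 2.* By Proposition 1,
$$\Phi(\varepsilon):=\mathbb E\big[\,|\mathcal R|\,(1-\lambda^{|\mathcal R|-1})\big]=c\sum_{\ell\ge1}v_\ell m_*^\ell\,U_\ell.$$
We show that $\Phi(\varepsilon)=\varepsilon^{\zeta+o(1)}$, where $\zeta=2\sigma/D\in(0,1)$.

**Upper bound.** Let $0<s<s'<\sigma$. In Lemma 5, we may replace $\min(1,y)^{2\sigma}$ by $y^{\sigma+s}$. Then (18) and Lemma 3 give, for every $\eta>0$,
$$e\le C\,\ell_\varepsilon^{-\sigma-s+\eta}\,h_{-s'}.$$
By (17), $U=\sum_j\mathsf T^je$. Lemma 4 therefore gives the same bound for $U$. The series $\sum_\ell v_\ell m_*^\ell\,\ell^{s'}$ converges, by (13). Letting $s\uparrow\sigma$ and $\eta\downarrow0$, we get $\Phi(\varepsilon)\le\varepsilon^{\zeta+o(1)}$.

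**Lower bound.** Fix $\eta>0$ and put $M=\ell_\varepsilon^{1+\eta}$. Since $N\lambda^{N-1}\le1/\varepsilon$ for all $N$, (11) gives
$$G^\lambda_\ell\le\varepsilon^{-1}m_*^{-\ell}S_\ell=\varepsilon^{-1}\ell^{-\sigma-D+o(1)}.$$
Hence $U_\ell\ge G_\ell/2$ for all $\ell\ge M$, once $\varepsilon$ is small.

Fix $s\in(\sigma,\frac1{2\theta})$ and write $h=h_{-s}$. Apply (16) at $0$, at $-s$, and at an exponent slightly below $-s$; the last controls the part of $\mathsf Th(\ell)$ coming from indices much larger than $\ell$. We find constants $\ell_0$ and $R>1$ such that
$$\mathsf T1(\ell)\le1\qquad\text{and}\qquad \mathsf T\big(h\mathbf 1_{[0,R\ell]}\big)(\ell)\ge h(\ell)\qquad\text{for }\ell>\ell_0.$$
Consequently $W=(h-h(\ell_0))_+\mathbf 1_{[0,RM]}$ satisfies $W\le\mathsf TW$ on $(\ell_0,M]$.

Let $c_\varepsilon$ be the minimum of $U/h$ on $(M,RM]$. By Lemma 4, $c_\varepsilon\ge M^{-\sigma-s-o(1)}$. The function $u=(c_\varepsilon W-U)_+$ is supported in $(\ell_0,M]$. It satisfies $u\le\mathsf Tu$, because $U\ge\mathsf TU$. So $u=0$ by (17), and $U_\ell\ge M^{-\sigma-s-o(1)}$ for each fixed $\ell>\ell_0$. By (13), some such $\ell$ has $v_\ell>0$. Letting $s\downarrow\sigma$ and $\eta\downarrow0$, we get $\Phi(\varepsilon)\ge\varepsilon^{\zeta+o(1)}$.

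**Conclusion.** Taking $\varepsilon=1/N$, we have shown that
$$\mathbb E\big[\,|\mathcal R|\min(1,|\mathcal R|/N)\big]=N^{-\zeta+o(1)}.$$
This gives $\mathbb P(|\mathcal R|\ge N)\le N^{-1-\zeta+o(1)}$ at once.

Fix $\eta>0$. Because $0<\zeta<1$, this tail bound shows that the values $|\mathcal R|\le N^{1-\eta}$ and $|\mathcal R|\ge N^{1+\eta}$ contribute negligibly to the expectation. Therefore
$$N^{1+\eta}\,\mathbb P\big(|\mathcal R|\ge N^{1-\eta}\big)\ge N^{-\zeta-o(1)}.$$
Letting $\eta\downarrow0$ gives the matching lower bound. ∎
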